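# Locally analytic decompletion in mixed characteristic for all $p$-adic Lie groups and all ramified towers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Porat proved that higher locally analytic vectors vanish over $\mathbf Z_p$-Tate algebras satisfying the Tate–Sen axioms, provided the Lie algebra is abelian. We remove the abelian hypothesis, as he conjectured. For the period rings of an arbitrary infinitely ramified $p$-adic Lie extension we also remove the Tate–Sen axioms, and we prove vanishing at a fixed radius of analyticity. It follows that Galois representations descend to integral locally analytic vectors along every such extension, and that the field of norms of every one-dimensional such extension lifts to characteristic $0$.

## 1. Introduction

Let a compact $p$-adic Lie group $\Gamma$ act continuously on a complete valued module $M$, on which $p$ need not be invertible. For an open uniform subgroup $G$ and $r>0$, let $C_r(G,M)$ be the space of functions $G\to M$ whose Mahler coefficients satisfy $v(f_\alpha)-r|\alpha|\to\infty$. Following Porat [P2, §§2, 3.5], put
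$$\mathrm R^i_{\rm la}(M)=\varinjlim_{G\to 1,\ r\to0}H^i(G,C_r(G,M)),\qquad M^{\rm la}=\mathrm R^0_{\rm la}(M)\subset M .$$

### Previous results

Let $M$ be finite free over a $\mathbf Z_p$-Tate algebra $\widetilde\Lambda$ satisfying the Tate–Sen axioms (TS1)–(TS4). Porat [P2, Theorem 3.1] proved that $\widetilde\Lambda\otimes_{\widetilde\Lambda^{\rm la}}M^{\rm la}=M$, and that $\mathrm R^i_{\rm la}(M)=0$ for $i\ge1$ if $\operatorname{Lie}\Gamma$ is abelian. His Conjecture 3.3 says that the last hypothesis is unnecessary.

The mixed characteristic formalism has since been developed by Porat [P3], who proves a cohomology comparison, and by Hauck [H]. I know of no vanishing theorem going beyond [P2] when $p$ is not invertible.

With $\mathbf Q_p$-coefficients more is known: see [Pan], [P1, Theorem C] and [ALRS, §5]. For the completion $\widehat K_\infty$ of any infinitely ramified $p$-adic Lie extension, descent is due to Berger–Colmez [BC16, Théorème 3.4], and vanishing is proved by Gao–Porat–Poyeton [GPP, Theorem 2.1].

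### Results

**Theorem A.** *Let $\Gamma$ be any compact $p$-adic Lie group acting on a $\mathbf Z_p$-Tate algebra $\widetilde\Lambda$ so that (TS1)–(TS4) of [P2, §3.2] hold. Let $M$ be a finite free $\widetilde\Lambda$-module with a continuous semilinear action. Then $\mathrm R^i_{\rm la}(M)=0$ for all $i\geq1$.*

This is Porat's conjecture. However, the axioms require a character with open image in $\mathbf Z_p^\times$, so they exclude, for example, $\operatorname{Lie}\Gamma=\mathfrak{sl}_2$. Our main theorem does not assume them.

Let $K/\mathbf Q_p$ be finite. Let $K_\infty/K$ be Galois, with $\Gamma=\operatorname{Gal}(K_\infty/K)$ a $p$-adic Lie group whose inertia subgroup is infinite. Let $F$ be the tilt of $\widehat K_\infty$, with $v(x)=v_p(x^\sharp)$. For $s>0$ put
$$W^s(F)=\Big\{\sum_{k\ge0}p^k[x_k]\in W(F):\ v(x_k)+ks\to\infty\Big\},\qquad v_s=\inf_k\,(v(x_k)+ks).$$
Up to normalisation of the radius, this is the ring $\widetilde{\mathbf A}^{(0,1/s]}$ of the tower. Give $W_n(F)=W^s(F)/p^n$ the quotient valuation. For $s\le s'$, let $\mathbf B^{[s,s']}(F)$ be the completion of $W^s(F)[1/p]$ for $\min(v_s,v_{s'})$. These are complete valued rings with continuous isometric $\Gamma$-actions (see [Col], [K2]).

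**Theorem B.** *Let $R$ be one of $F$, $W_n(F)$, $W^s(F)$, $\mathbf B^{[s,s']}(F)$, $\widehat K_\infty$. Let $M$ be a finite free $R$-module with a continuous semilinear $\Gamma$-action.*

1. *For every sufficiently small open uniform $G\subset\Gamma$ there is $r_0>0$ such that*
$$H^i(G,C_r(G,M))=0\qquad\text{for all } i\ge1 \text{ and } 0<r<r_0 .$$
*In particular $\mathrm R^i_{\rm la}(M)=0$ for $i\ge1$.*
2. *$M^{\rm la}$ is dense in $M$ and free over $R^{\rm la}$, and $R\otimes_{R^{\rm la}}M^{\rm la}\to M$ is an isomorphism.*

The main new cases are $F$, $W_n(F)$ and $W^s(F)$. Part 1 strengthens [P2] even for abelian towers satisfying the axioms, because each group vanishes before passing to the limit. For the two $\mathbf Q_p$-algebras I make no priority claim for descent or for vanishing in the limit.

Put $\mathbf C=\mathbf C_p^\flat$, $H_\infty=\operatorname{Gal}(\overline K/K_\infty)$, $W^\dagger=\bigcup_sW^s$ and $W^\dagger(F)^{\rm la}=\bigcup_sW^s(F)^{\rm la}$.

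**Corollary C.**

1. *$W^s(F)^{\rm la}/p^n=W_n(F)^{\rm la}$ for all $s$ and $n$.*
2. *Let $T$ be a free $\mathbf Z_p$-representation of $G_K$ of rank $m$. Then $D(T)=\bigcup_s\big((W^s(\mathbf C)\otimes T)^{H_\infty}\big)^{\rm la}$ is free of rank $m$ over $W^\dagger(F)^{\rm la}$, and*
$$W^\dagger(\mathbf C)\otimes_{W^\dagger(F)^{\rm la}}D(T)\xrightarrow{\ \sim\ }W^\dagger(\mathbf C)\otimes_{\mathbf Z_p}T .$$
3. *If $\dim\Gamma=1$, the field of norms of $K_\infty/K$ has a Cohen ring $A\subset W(F)$ that is stable under $\varphi$ and $\Gamma$, and in which $A\cap W^\dagger(F)$ is $p$-adically dense.*

Part 1 implies the surjectivity suggested in [P2, §4.3]. Part 2 is the descent conjectured by Kedlaya [K1]; see also [Poy].

**A conflict with the literature.** Parts 2 and 3 contradict the preprint [Poy], which asserts that both fail for the anticyclotomic extension of $\mathbf Q_{p^2}$. It argues that a lift would give a nonconstant Frobenius-invariant element of the fraction field of a Robba ring, and then argues that no such element exists. I have not located a specific error there, and nothing from [Poy] is used below.

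There is independent reason to expect such an element. On the height two Lubin–Tate deformation disc, division by the canonical subgroup is an overconvergent Frobenius lift. Its square commutes with $\mathbf Z_{p^2}^\times/\mathbf Z_p^\times$ and preserves the Gross–Hopkins period map [GH]. This is offered only as evidence and plays no part in the proofs.

### Method

We run Sen's method, in the form given by Berger–Colmez [BC08], inside a noncommutative distribution algebra. Together with the antiderivative series of [P2, §3.5], this gives Theorem A.

For Theorem B we first work in characteristic $p$. By duality, a failure of vanishing produces an almost invariant distribution. Its logarithmic derivative would force a ramified character to be unramified. The resulting estimate is strong enough to survive deformation to the other rings. That last step is in the spirit of Kedlaya's proof of the Cherbonnier–Colmez theorem [K2].

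## 2. Cohomology with bounded loss

A *valued module* is a $\mathbf Z_p$-module $V$, separated and complete for a function $v:V\to\mathbf R\cup\{\infty\}$ such that
$$v(x+y)\ge\min(v(x),v(y)),\qquad v(zx)\ge v(x)\ \ (z\in\mathbf Z_p),\qquad v(px)\ge v(x)+\delta$$
for some $\delta>0$. If $pV=0$, any $\delta$ is allowed. For valued rings, and valued modules over them, we also require $v(1)=0$ and $v(xy)\ge v(x)+v(y)$.

Profinite groups act continuously and by isometries. Cochains are continuous and carry the infimum valuation. A finite free semilinear module is valued by choosing a basis. A small open subgroup then acts isometrically, and $\mathrm R^i_{\rm la}$ does not depend on the basis.

For $i\ge 1$, call a valued $\mathcal G$-module *$c$-exact in degree $i$* if every $i$-cocycle $z$ equals $dy$ for some $y$ with $v(y)\ge v(z)-c$. For $a>0$ define
$$S^aV=\bigoplus_{t\in\mathbf R}S^a_tV,\qquad S^a_tV=V^{\ge t}/V^{\ge t+a}.$$
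This is a graded, discrete, $p$-power torsion $\mathcal G$-module. For $c\geq 0$, the inclusions induce operators $\tau^c:S^a_tV\to S^a_{t-c}V$.

**Lemma 2.1.** *Let $i\ge1$.*

1. *If $c<a$ and $\tau^c$ kills $H^i(\mathcal G,S^aV)$, then $V$ is $c$-exact in degree $i$.*
2. *If $V$ is $c$-exact in degrees $i$ and $i+1$, then $\tau^{2c}$ kills $H^i(\mathcal G,S^aV)$ for every $a$.*

*Proof.* (1) Given a cocycle $z$, the hypothesis gives a locally constant cochain $y$ with $v(y)\ge v(z)-c$ and $v(z-dy)\ge v(z)+a-c$. Repeat with $z-dy$ and sum.

(2) The sequence $H^i(\mathcal G,V^{\ge t})\to H^i(\mathcal G,S^a_tV)\to H^{i+1}(\mathcal G,V^{\ge t+a})$ is exact. Lowering $t$ by $c$ induces zero on both outer terms. ∎

Let $\Lambda$ be a commutative valued ring with a $\mathcal G$-action, and let $H\subset\mathcal G$ be closed and normal. Consider Tate's condition:

**(T1)** For each open normal $H'\subset H$ there is $\theta\in\Lambda^{H'}$ with $v(\theta)\ge-c$ and $\sum_{h\in H/H'}h(\theta)=1$.

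**Lemma 2.2.** *Assume (T1). Let $V$ be a valued $\Lambda$-module with semilinear $\mathcal G$-action, and let $i\geq 1$.*

1. *As an $H$-module, $V$ is $c$-exact in degree $i$.*
2. *If one of the $\mathcal G$-module $V$ and the $\mathcal G/H$-module $V^H$ is $c'$-exact in degrees $i$ and $i+1$, then the other is $(2c'+(2i+1)c)$-exact in degree $i$.*

*Proof.* (1) Multiplication by $\theta$ is an additive endomorphism of $(S^aV)^{H'}$ of degree $-c$. Its trace under $H/H'$ is $\tau^c$. A trace factors through an induced module, so $\tau^c$ kills $H^i(H/H',(S^aV)^{H'})$. Pass to the limit over $H'$ and apply Lemma 2.1(1) with $a>c$.

(2) By (1) and Lemma 2.1(2), $\tau^{2c}$ kills $H^q(H,S^aV)$ for $q\ge1$. By (1) in degree one, $\tau^c$ kills the cokernel of the injection $S^a(V^H)\to(S^aV)^H$. The Hochschild–Serre spectral sequence for discrete modules now shows that $\tau^{(2i+1)c}$ kills the kernel and cokernel of
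$$H^i(\mathcal G/H,S^a(V^H))\longrightarrow H^i(\mathcal G,S^aV).$$
Take $a$ large and apply both parts of Lemma 2.1. ∎

## 3. Functions and distributions

Let $G$ be uniform, with ordered basis $g_1,\dots,g_d$. Write $[g]$ for the image of $g$ in $\mathbf Z_p[[G]]$. Let $J$ be the maximal ideal of this ring, and put $b^\alpha=([g_1]-1)^{\alpha_1}\cdots([g_d]-1)^{\alpha_d}$.

We use the following results of Lazard [DDMS, §7.4]. Each element of $\mathbf Z_p[[G]]$ is uniquely a series $\sum c_\alpha b^\alpha$ with $c_\alpha\in\mathbf Z_p$, and
$$J^k=\Big\{\sum c_\alpha b^\alpha:\ v_p(c_\alpha)+|\alpha|\ge k\Big\}.\tag{3.1}$$
The ring $\mathbf F_p[[G]]$ is a noetherian domain, and its $J$-adic graded ring is the commutative polynomial ring on the classes of the $[g_i]-1$. We also use the standard fact that $G$ has cohomological dimension $d$.

Let $M$ be a valued module. A continuous function $f:G\to M$ extends to a continuous linear map on $\mathbf Z_p[[G]]$. With $f_\alpha=f(b^\alpha)$, its Mahler expansion is
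$$f(g_1^{x_1}\cdots g_d^{x_d})=\sum_\alpha f_\alpha\binom x\alpha.$$
**We always take $0<r<\delta$.** The space $C_r(G,M)$ is complete for $v_r(f)=\inf_\alpha(v(f_\alpha)-r|\alpha|)$.

Put $m_k(f)=\inf v(f(J^k))$. By (3.1),
$$v(f_\alpha)\ge m_{|\alpha|}(f),\qquad m_k(f)\ge\inf_\alpha\big(v(f_\alpha)+\delta\max(0,k-|\alpha|)\big).$$
Hence $f\in C_r(G,M)$ if and only if $m_k(f)-rk\to\infty$, and then $v_r(f)=\inf_k(m_k(f)-rk)$. This description has three consequences.

* The space $C_r(G,M)$ and its valuation do not depend on the basis. They are preserved by inversion and by automorphisms of $G$.
* Restriction to an open uniform subgroup preserves $C_r$ and does not decrease $v_r$.
* For $\mu\in J^k$, the right translation $(\mu f)(\nu)=f(\nu\mu)$ preserves $C_r$ and raises $v_r$ by at least $kr$.

If $G$ acts on $M$, then $C_r(G,M)$ is therefore a valued $G$-module under
$$(g*f)(x)=g(f(xg)).$$
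Inversion identifies this with the action used in [P2]. Evaluation at $1$ identifies $C_r(G,M)^G$ with the module $M^{G,r}$ of vectors whose orbit map lies in $C_r(G,M)$.

A $\mathbf Z_p$-valued polynomial in $x$ of total degree at most $k$ is a $\mathbf Z_p$-combination of the $\binom x\alpha$ with $|\alpha|\le k$. So $C_r(G,\Lambda)$ is a valued ring whenever $\Lambda$ is. Moreover, a continuous homomorphism $\ell:G\to\mathbf Z_p$ is linear in $x$, so
$$v_r\Big(\tbinom{\ell}{k}f\Big)\ge v_r(f)-kr.\tag{3.2}$$

For a commutative valued ring $\Lambda$, define
$$D_r(\Lambda)=\Big\{\sum\lambda_\alpha b^\alpha:\ \lambda_\alpha\in\Lambda,\ v(\lambda_\alpha)+r|\alpha|\to\infty\Big\},\qquad v_r=\inf_\alpha\,(v(\lambda_\alpha)+r|\alpha|).$$
By (3.1), the product of $\mathbf Z_p[[G]]$ extends $\Lambda$-bilinearly and makes $D_r(\Lambda)$ a valued ring in which $\Lambda$ is central. The map $g\mapsto[g]$ is continuous, and $v_r([g]-1)\ge r$.

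Each $f\in C_r(G,\Lambda)$ defines a continuous $\Lambda$-linear form on $D_r(\Lambda)$. The formula $(Uf)(\mu)=f(\mu U)$ makes $C_r(G,\Lambda)$ a left $D_r(\Lambda)$-module, with $v_r(Uf)\ge v_r(U)+v_r(f)$.

When a group acts on $\Lambda$, the notations $g(U)$ and $g(f)$ mean the action **on coefficients only**.

## 4. Sen's method and the proof of Theorem A

A *Sen datum with constant $c>0$* consists of $(\mathcal G,H,\Lambda)$ satisfying (T1), an element $\gamma\in\mathcal G$ topologically generating $\mathcal G/H\cong\mathbf Z_p$, and a closed $\gamma$-stable subring $\Lambda_0\subset\Lambda^H$, subject to two conditions.

**(T2)** There is a $\Lambda_0$-linear, $\gamma$-equivariant projector $P:\Lambda^H\to\Lambda_0$ with $v(Px)\ge v(x)-c$.

**(T3)** On $\Lambda_1=\ker P$ the map $\gamma-1$ is bijective, and $v((\gamma-1)^{-1}x)\ge v(x)-c$.

Fix a Sen datum, a uniform group $G$ and a radius $r$. Write $\mathcal A(\Lambda)=\mathrm M_m(D_r(\Lambda))$, and use the same notation for coefficients in $\Lambda^H$, $\Lambda_0$ or $\Lambda_1$. The next lemma is the argument of [BC08, §3.2], applied to this algebra.

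**Lemma 4.1.** *Let $g\mapsto U_g\in\mathcal A(\Lambda)$ be continuous on $\mathcal G$, with $U_{gh}=U_g\,g(U_h)$ and $v_r(U_g-1)\ge5c$. There is $B\in\mathcal A(\Lambda)$ with $v_r(B-1)>0$ such that $U'_g=B^{-1}U_g\,g(B)$ satisfies*
$$U'_h=1\ \ (h\in H),\qquad U'_\gamma\in\mathcal A(\Lambda_0),\qquad v_r(U'_\gamma-1)\ge3c .$$

*Proof. Step 1.* Suppose $v_r(U_h-1)\ge e>c$ on $H$. Choose an open normal $H'\subset H$ on which $v_r(U_h-1)\ge e+c+1$, and take $\theta$ as in (T1). Put $B_1=\sum_\sigma\sigma(\theta)U_\sigma$, where $\sigma$ runs over representatives of $H/H'$. Then $v_r(B_1-1)\ge e-c$.

For $h\in H$ we have $U_h\,h(B_1)=\sum_\sigma h\sigma(\theta)U_{h\sigma}$. Writing $h\sigma=\sigma'h'$ with $h'\in H'$ shows that $v_r(U_h\,h(B_1)-B_1)\ge e+1$. So changing basis by $B_1$ improves $e$ to $e+1$.

Iterate, starting from $e=5c$. In the limit we get a cocycle that is trivial on $H$, hence takes values in $\mathcal A(\Lambda^H)$, and satisfies $v_r(U_\gamma-1)\ge4c$.

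*Step 2.* Write $U_\gamma=1+U_0+U_1$ with $U_j\in\mathcal A(\Lambda_j)$. Then $v_r(U_0)\ge3c$ and $v_r(U_1)\ge t$, where $t\ge3c$. Put $Y=(1-\gamma)^{-1}U_1$, so that $v_r(Y)\ge t-c$. We have
$$(1+Y)^{-1}U_\gamma\,(1+\gamma(Y))=1+U_0+Z,\qquad (1+Y)Z=(U_0+U_1)\gamma(Y)-YU_0 .$$
Thus $v_r(Z)\ge t+2c$, and both $PZ$ and $(1-P)Z$ have valuation at least $t+c$. The hypotheses now hold with $t+c$ in place of $t$. Iterate; the product of the changes of basis converges. ∎

Let $\mathcal G$ act on $V=C_r(G,\Lambda)^m$ by $g*f=U_g\,g(f)$. Multiplication by $B$ is an isometry, and it identifies the action defined by $U'$ with this one. After this identification,
$$V^H=V_0\oplus V_1,\qquad V_j=C_r(G,\Lambda_j)^m,$$
and $\gamma$ acts on each summand by $\Theta f=U'_\gamma\,\gamma(f)$. Note that
$$\Theta-1=(\gamma-1)+(U'_\gamma-1)\gamma.\tag{4.1}$$

**Lemma 4.2.**

1. *$\Theta-1$ is bijective on $V_1$, and its inverse lowers $v_r$ by at most $c$.*
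2. *$V$ is $(2i+1)c$-exact in each degree $i\ge2$.*
3. *Suppose each $f\in V_0$ equals $(\Theta-1)h$ with $h\in V_0$ and $v_r(h)\ge v_r(f)-c_0$. Then $V$ is $c'$-exact in degree $1$, where $c'$ depends only on $c$ and $c_0$.*

*Proof.* Part 1 follows from (4.1), (T3) and a geometric series.

The cohomology of $\mathbf Z_p$ with values in $S^a(V^H)$ is the cokernel of $\Theta-1$ in degree $1$, and is zero in higher degrees. By Lemma 2.1(1), $V^H$ is $0$-exact in degrees at least $2$. Under the hypothesis of part 3, it is also $(c+\max(c,c_0))$-exact in degree $1$. Apply Lemma 2.2(2). ∎

### Proof of Theorem A

The axioms (TS1)–(TS4) provide a character $\chi$ and a constant $c=\max(c_1,c_2,c_3)$ with the following property. Every sufficiently small open subgroup $G'$ carries a Sen datum with constant $c$, with $\mathcal G=G'$, $H=G'\cap\ker\chi$ and $\Lambda=\widetilde\Lambda$, such that in addition:

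**(T4)** There is $t>0$ with $v((\gamma-1)x)\ge v(x)+t$ for all $x\in\Lambda_0$.

Indeed, take $\Lambda_0=\Lambda_{H,n}$ and $P=R_{H,n}$ for $n$ large. Here (TS3) is read, as in [BC08], for $n\ge\max(n(G'),n(\gamma))$. This property is all we use.

Fix a basis of $M$, an open uniform $G$ acting isometrically, and $0<r<\delta$. On $V=C_r(G,M)=C_r(G,\widetilde\Lambda)^m$ the action is $g*f=U_g\,g(f)$, where $U_g=\operatorname{Mat}(g)[g]$. By continuity, we can choose an open uniform $G'\subset G$ as above on which $v_r(U_g-1)\ge5c$. Put $\varepsilon=\min(t,3c)$ and choose $0<r'<\min(r,\varepsilon)$. It suffices to show that
$$H^i(G',C_r(G,M))\longrightarrow H^i(G',C_{r'}(G',M))$$
is zero for all $i\ge1$. For $i\ge2$ the source vanishes by Lemma 4.2(2).

Take a $1$-cocycle. By Lemma 2.2(1), we may assume that it vanishes on $H$. It is then determined by its value $f\in V^H$ at $\gamma$. By Lemma 4.2(1), we may assume that $f$ lies in the summand corresponding to $V_0$. Write $\nabla h=\gamma*h-h$. Then (4.1) and (T4) give
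$$v_r(\nabla^kf)\ge v_r(f)+k\varepsilon .$$

Restrict all functions to $G'$. Let $\ell:G'\to\mathbf Z_p$ be the homomorphism with kernel $H$ and $\ell(\gamma)=1$, and put
$$\Phi=\sum_{k\ge0}(-1)^k\binom{\ell}{k+1}\,\big(\gamma^{-k-1}*\nabla^kf\big).$$
By (3.2), the $k$-th term has $v_{r'}\ge v_r(f)+k\varepsilon-(k+1)r'$. So the series converges in $C_{r'}(G',M)^H$. The identity
$$\nabla\Big(\tbinom{\ell}{k+1}h\Big)=\tbinom{\ell}{k+1}\nabla h+\tbinom{\ell}{k}(\gamma*h)$$
shows that $\nabla\Phi$ telescopes to $f$. Hence the cocycle becomes the coboundary of $\Phi$. ∎

## 5. Vanishing at every radius in characteristic $p$

The field $\mathbf C$ has value group $\mathbf Q$ and contains its residue field $\overline{\mathbf F}_p$. We use two standard facts.

**(F1)** The field $\widehat K_\infty$ is perfectoid, $F=\mathbf C^{H_\infty}$, and $H_\infty$ is the absolute Galois group of $F$ ([CG, Theorem 2.13], [Sch, §3]).

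Consequently (T1) holds for $(H_\infty,\mathbf C)$ with any $c>0$: take an element of trace $1$ and extract $p$-power roots.

**(F2)** For each finite $L/\mathbf Q_p$ there is a Sen datum with $\mathcal G=G_L$ and $\Lambda=\mathbf C$, in which $\Lambda_0=E$ is a local field with finite residue field. The element $\gamma$ acts on $E$ with infinite order.

This is the classical cyclotomic theory. Reduce the normalised traces of [BC08, Proposition 4.2.1] (see [Col, §§8–9]) modulo $p$. Then take invariants under the finite torsion subgroup of $\operatorname{Gal}(L(\mu_{p^\infty})/L)$. The group $H$ cuts out the cyclotomic $\mathbf Z_p$-extension of $L$, and $E$ is $\varphi^{-n}$ of its field of norms, for $n$ large.

**Lemma 5.1.** *Let $\ell:G_K\to\mathbf F_p$ be a ramified continuous homomorphism, and let $A>0$. There is $N_0>0$ such that no $y\in\mathbf C$ satisfies*
$$v(y)\ge-A\qquad\text{and}\qquad v(gy-y-\ell(g))\ge N_0\quad\text{for all }g\in G_K.$$

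*Proof.* Otherwise there is a bounded sequence $y_n$ with $gy_n-y_n\to\ell(g)$ uniformly in $g$. Take the datum (F2) for $G_L=\ker\ell$.

The cocycles $h\mapsto hy_n-y_n$ on $H$ tend to $0$. By Lemma 2.2(1), after changing $y_n$ by a null sequence we may assume $y_n\in\mathbf C^H$. Since $(\gamma-1)y_n\to0$, conditions (T2) and (T3) give $(1-P)y_n\to0$. So we may assume $y_n\in E$.

The field $E$ is locally compact, so a subsequence converges to some $y\in E$. Then $gy-y=\ell(g)$ for all $g\in G_K$, and in particular $y\in E^{\gamma=1}$. This closed subfield is finite. Otherwise $E$ would be a finite extension of it, and $\gamma$ would have finite order on $E$. Thus $y\in\overline{\mathbf F}_p$, so inertia fixes $y$ and $\ell$ is unramified. This is a contradiction. ∎

Call an open uniform subgroup $G\subset\Gamma$ *ramified* if some continuous homomorphism $\ell:G\to\mathbf F_p$ is nontrivial on inertia. All sufficiently small $G$ are ramified. If $d\ge2$, this holds because $G$ modulo inertia is procyclic, whereas $G/G^p\cong\mathbf F_p^d$. If $d=1$, it holds because inertia is open.

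For the rest of this section, fix a ramified $G$ and such an $\ell$. Replace $K$ by $K_\infty^G$, so that $G$ is a quotient of $G_K$.

**Proposition 5.2.** *Given $A>0$, there is $N>0$ with the following property. Let $r\in(0,A]$ be irrational and let $0\ne x\in D_r(\mathbf C)$. Then there is no family $(u_g)_{g\in G_K}$ in $\mathbf C$ with $v(u_g)=0$ and*
$$v_r\big(x[g]-u_g\,g(x)\big)\ge v_r(x)+N\qquad\text{for all }g\in G_K.\tag{5.1}$$

*Proof. A larger ring.* Let $\Omega=\mathbf F_p[[G]]$, and let $Q$ be its Ore skew field of fractions. Since $\operatorname{gr}\Omega$ is a domain, the $J$-adic order extends to a valuation $\deg$ on $Q$.

The formula $\partial[g]=\ell(g)[g]$ defines a continuous derivation of $\Omega$. By the Leibniz rule it lowers $\deg$ by at most $1$. Its extension to $Q$, given by $\partial(ab^{-1})=(\partial a)b^{-1}-ab^{-1}(\partial b)b^{-1}$, has the same property.

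On $Q\otimes_{\mathbf F_p}\mathbf C$ put
$$w(z)=\sup\Big\{\min_j\big(r\deg q_j+v(\lambda_j)\big):\ z=\sum_jq_j\otimes\lambda_j\Big\}.$$
This function is ultrametric and satisfies $w(zz')\ge w(z)+w(z')$. Let $\mathcal Q$ be the separated completion. The group $G_K$ acts isometrically on $\mathcal Q$ through $\mathbf C$. The derivation $\partial$ extends $\mathbf C$-linearly, commutes with $G_K$, and lowers $w$ by at most $r$. There is an equivariant ring homomorphism $D_r(\mathbf C)\to\mathcal Q$ under which $w\ge v_r$.

Choose an $\mathbf F_p$-linear form $Q\to\mathbf F_p$ that sends $1$ to $1$ and vanishes on $\{\deg>0\}$. It induces an equivariant $\mathbf C$-linear map $\operatorname{pr}:\mathcal Q\to\mathbf C$ with
$$\operatorname{pr}(1)=1,\qquad v(\operatorname{pr}z)\ge w(z).$$

*The element $x$ is invertible in $\mathcal Q$.* Write $x=\sum\lambda_\alpha b^\alpha$. As $r$ is irrational, all indices attaining $v_r(x)$ have the same $|\alpha|=k$ and the same $v(\lambda_\alpha)$. Multiplying $x$ by a nonzero scalar does not affect the assertion of the proposition. We may therefore assume
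$$x=q+x_1,\qquad 0\neq q=\sum_{|\alpha|=k}c_\alpha b^\alpha,\quad c_\alpha\in\overline{\mathbf F}_p,\qquad v_r(x_1)>kr .$$

The symbol of $q$ is a nonzero homogeneous polynomial over a finite field. Let $q'$ be a lift of the product of its other Galois conjugates, and let $n\in\Omega$ be a lift of its norm to $\mathbf F_p$. Then $v_r(q')=r(\deg n-k)$, and both $xq'-n$ and $q'x-n$ have $v_r>r\deg n$.

Since $w(n^{-1})\ge-r\deg n$, geometric series show that $xq'$ and $q'x$ are invertible in $\mathcal Q$. Hence $x$ is invertible, and $w(x^{-1})\ge-kr=-v_r(x)$.

*The logarithmic derivative.* For $z\in\mathcal Q^\times$ put $\operatorname{dlog}z=(\partial z)z^{-1}$. Suppose that (5.1) holds, and set $z_1=u_g\,g(x)$ and $z_2=x[g]$. Then
$$w(\operatorname{dlog}x)\ge-r,\qquad \operatorname{dlog}z_1=g(\operatorname{dlog}x),\qquad\operatorname{dlog}z_2=\operatorname{dlog}x+\ell(g).$$
Moreover,
$$\operatorname{dlog}z_1-\operatorname{dlog}z_2=\big(\partial(z_1-z_2)-(\operatorname{dlog}z_2)(z_1-z_2)\big)z_1^{-1}$$
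has $w\ge N-r$. So $y=\operatorname{pr}(\operatorname{dlog}x)$ satisfies $v(y)\ge-A$ and $v(gy-y-\ell(g))\ge N-A$ for all $g$. For $N=N_0+A$, this contradicts Lemma 5.1. ∎

**Theorem 5.3.** *For ramified $G$ there is $\kappa>0$ such that, for every $r>0$, the $G$-module $C_r(G,F)$ is $\kappa r$-exact in all degrees $i\ge1$.*

*Proof. Step 1: reductions.* Take the datum (F2) for $G_K$, with constant $c$, and put $r_1=5c$. The map $f\mapsto f^p$ is an equivariant additive bijection $C_r(G,F)\to C_{pr}(G,F)$ that multiplies valuations by $p$. It is therefore enough to bound the loss uniformly for $r\in[r_1,pr_1)$.

In degrees above $d$ the loss is $0$, by Lemma 2.1(1). For the finitely many remaining degrees, (F1) and Lemma 2.2(2) reduce us to the $G_K$-module $C_r(G,\mathbf C)$, whose $H_\infty$-invariants are $C_r(G,F)$.

Apply Lemma 4.1 to $U_g=[g]\in D_{r_1}(\mathbf C)$. We obtain $B$, $U'_g$, and $U:=U'_\gamma\in D_{r_1}(E)$. These serve for all $r\ge r_1$, since $v_r\ge v_{r_1}$ on distributions. By Lemma 4.2, it remains to solve
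$$(\Theta-1)h=f\quad\text{in }C_r(G,E),\qquad\text{where }\Theta h=U\gamma(h),$$
with a loss independent of $f$ and of $r\in[r_1,pr_1)$.

*Step 2: the adjoint is bounded below.* Choose an additive map $\omega:E\to\mathbf F_p$ that vanishes on $E^{>0}$ but not on $E^{\ge0}$. By the self-duality of local fields, every continuous additive map $E\to\mathbf F_p$ is $z\mapsto\omega(zy)$ for a unique $y\in E$. In particular $\omega(\gamma z)=\omega(uz)$ for some $u$ with $v(u)=0$.

Define $\Psi\mu=u\,\gamma^{-1}(\mu U)-\mu$ on $D_r(E)$. Then
$$\omega\big(((\Theta-1)h)(\mu)\big)=\omega\big(h(\Psi\mu)\big).\tag{5.2}$$
Take $N$ from Proposition 5.2 with $A=pr_1$. We claim that, for irrational $r\in[r_1,pr_1)$,
$$v_r(\Psi\mu)\le v_r(\mu)+N\qquad(\mu\in D_r(E)).\tag{5.3}$$

Suppose that $\mu$ violates this. Write $\equiv$ for congruence modulo elements of valuation at least $v_r(\mu)+N$. Let $\Sigma$ be the set of $g\in G_K$ such that $\mu U'_g\equiv u_g\,g(\mu)$ for some $u_g\in\mathbf C$ of valuation $0$.

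The set $\Sigma$ contains $\gamma$, by assumption. It also contains $H$ and a neighbourhood of $1$. It is closed under products, because for $g,h\in\Sigma$,
$$\mu U'_{gh}=\mu U'_g\,g(U'_h)\equiv u_g\,g(\mu U'_h)\equiv u_g\,g(u_h)\,gh(\mu).$$
So $\Sigma=G_K$. Now $x=\mu B^{-1}$ satisfies $v_r(x)=v_r(\mu)$ and
$$x[g]=\mu U'_g\,g(B)^{-1}\equiv u_g\,g(x).$$
This contradicts Proposition 5.2 and proves (5.3).

*Step 3: solving the equation.* Since $\Theta-1$ is additive and continuous, it suffices to treat a single Mahler term $f=f_\alpha\binom x\alpha$ with uniform loss. Choose an irrational $\rho\in(r,pr_1)$ with $(\rho-r)|\alpha|\le1$. Put $t=v_\rho(f)$, so that $t\ge v_r(f)-1$.

If $v_\rho(\Psi\mu)>N-t$, then $v_\rho(\mu)>-t$ by (5.3), and so $\omega(f(\mu))=0$. By linear algebra over $\mathbf F_p$, there is therefore an additive map $\psi:D_\rho(E)\to\mathbf F_p$ with
$$\psi(\Psi\mu)=\omega(f(\mu))\ \text{ for all }\mu,\qquad\psi=0\ \text{ on }\{v_\rho>N-t\}.$$

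Define $h_\beta\in E$ by $\psi(zb^\beta)=\omega(zh_\beta)$ for $z\in E$. The fractional ideal $h_\beta E^{>N-t-\rho|\beta|}$ is killed by $\omega$, so it lies in $E^{>0}$. If $e$ denotes the valuation of a uniformiser of $E$, this gives
$$v(h_\beta)\ge t+\rho|\beta|-N-e .$$
As $\rho>r$, the function $h=\sum h_\beta\binom x\beta$ lies in $C_r(G,E)$, and $v_r(h)\ge v_r(f)-(N+e+1)$.

By continuity, $\psi(\mu)=\omega(h(\mu))$ on $D_r(E)$. So (5.2) gives $\omega(((\Theta-1)h)(\mu))=\omega(f(\mu))$ for all $\mu\in D_r(E)$. Taking $\mu=zb^\beta$ for all $z$ and $\beta$ yields $(\Theta-1)h=f$. ∎

## 6. Proof of Theorem B

The loss $\kappa r$ tends to $0$ with $r$. This lets us transfer Theorem 5.3 to modules that agree with sums of copies of $F$ only to a fixed finite precision.

Call a valued $G$-module $M$ *$F$-free modulo $a$* if $S^aM$ is isomorphic to a direct sum of copies of $S^aF$ with shifted gradings. The isomorphism must respect the grading, the $G$-action and all the operators $\tau^c$.

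**Theorem 6.1.** *Let $G$ be ramified, with $\kappa$ as in Theorem 5.3. Let $M$ be $F$-free modulo $a$, where $2a\le\delta$. If $r<a$ and $2\kappa r<a$, then $C_r(G,M)$ is $2\kappa r$-exact in all degrees $i\ge1$.*

*Proof.* Taking Mahler coefficients gives
$$S^a_tC_r(G,M)=\bigoplus_\alpha S^a_{t+r|\alpha|}M .$$
Write $b^\alpha[g]=\sum_\beta c_{\alpha\beta}(g)b^\beta$. Then $(g*f)_\alpha=\sum_\beta c_{\alpha\beta}(g)\,g(f_\beta)$, and $v_p(c_{\alpha\beta}(g))\ge|\alpha|-|\beta|$ by (3.1).

If $v_r(f)\ge t$, each term with $|\beta|<|\alpha|$ has valuation at least $t+r|\alpha|+(\delta-r)\ge t+r|\alpha|+a$. So the action on $S^aC_r(G,M)$ is
$$(g*f)_\alpha=\sum_{|\beta|\ge|\alpha|}c_{\alpha\beta}(g)\,\tau^{r(|\beta|-|\alpha|)}g(f_\beta).$$

This formula involves only $S^aM$, its $G$-action and the operators $\tau^c$. It is compatible with direct sums and shifts. Hence $S^aC_r(G,M)$ is a direct sum of shifts of $S^aC_r(G,F)$. By Theorem 5.3 and Lemma 2.1(2), $\tau^{2\kappa r}$ kills its higher cohomology. Apply Lemma 2.1(1). ∎

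**Lemma 6.2.** *Each ring $R$ in Theorem B is $F$-free modulo $a=\delta/2$, compatibly with the action of all of $\Gamma$. Here $\delta=1$ for $F$ and $\widehat K_\infty$, and $\delta=s$ for the other rings.*

*Proof.* For $F$ there is nothing to prove.

For $\widehat K_\infty$, the map $x\mapsto x^\sharp$ is multiplicative and equivariant, and it preserves valuations. It identifies the value groups and induces $\mathcal O_F/\{v\ge1\}\cong\mathcal O_{\widehat K_\infty}/p$. By scaling, it induces $S^aF\cong S^a\widehat K_\infty$ for $a\le1$.

In the remaining cases, a dense subring of $R$ consists of series $\sum_kp^k[x_k]$, with valuation $\inf_k(v(x_k)+w_k)$. The weights are:

* $w_k=ks$ with $0\le k<n$, for $W_n(F)$;
* $w_k=ks$ with $k\ge0$, for $W^s(F)$;
* $w_k=\min(ks,ks')$ with $k\in\mathbf Z$, for $\mathbf B^{[s,s']}(F)$.

In each case $w_{k+1}\ge w_k+s$. Homogeneity of Witt addition gives
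$$[x+y]-[x]-[y]=\sum_{j\ge1}p^j[z_j],\qquad v(z_j)\ge\min(v(x),v(y)).$$
So for $a\le s$, the rule $(x_k)\mapsto\sum p^k[x_k]$ defines an additive map $\bigoplus_kS^a_{t-w_k}F\to S^a_tR$. It is bijective by the formula for the valuation, and it commutes with $\Gamma$ and with the $\tau^c$. ∎

*Proof of Theorem B(1).* Choose a basis of $M$. If $G$ is small enough, then $G$ is ramified and $v(\operatorname{Mat}(g)-1)\ge a$ on $G$. Thus $S^aM=(S^aR)^m$ as $G$-modules. Theorem 6.1 applies, with $r_0=\min(a,a/(2\kappa))$. ∎

*Proof of Theorem B(2).* Let $x\in M$ and $e\in\mathbf R$. Choose $G$ as above, small enough that $v(gx-x)\ge e+1$ on $G$. Then choose $r<r_0$ with $2\kappa r\le1$.

View $x$ as a constant function in $C_r(G,M)$. Its coboundary has valuation at least $e+1$. By Theorem 6.1, this coboundary equals $dy$ for some $y$ with $v_r(y)\ge e$. The function $x-y$ is invariant, so $x-y(1)\in M^{\rm la}$, and $v(y(1))\ge e$. This proves density.

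A family sufficiently close to a basis is a basis. So $M$ has a basis $\mathbf e$ contained in $M^{\rm la}$. We show that any such basis is an $R^{\rm la}$-basis of $M^{\rm la}$, following [BC16, Proposition 2.3].

Write $g(\mathbf e)=\mathbf e\,Z(g)$. For small $G$ and $r$, we have $Z\in\mathrm M_m(C_r(G,R))$ and $v(Z(g)-1)\ge1$ on $G$. The Mahler coefficients of $Z-1$ then have valuations that are at least $1$ and grow at least linearly. After decreasing $r$, we get $v_r(Z-1)>0$, so $Z$ is invertible over $C_r(G,R)$.

For $x\in R^m$ we have $g(\mathbf e x)=\mathbf e\,Z(g)\,g(x)$. Hence $\mathbf ex\in M^{\rm la}$ if and only if $x\in(R^{\rm la})^m$. ∎

## 7. Proof of Corollary C

### Part 1

Let $G$ be ramified, and suppose $\max(r,2\kappa r)<s/2$. We prove the more precise statement
$$W^s(F)^{G,r}/p^n=W_n(F)^{G,r}.\tag{7.1}$$

Take an invariant element of $C_r(G,W_n(F))$. Lift its Mahler coefficients without changing their valuations, to get $f\in C_r(G,W^s(F))$. Multiplication by $p^n$ shifts $v_s$ by exactly $ns$. So $df=p^nz$ for a continuous cocycle $z$ with values in $C_r(G,W^s(F))$. By Theorem 6.1 and Lemma 6.2, $z=dy$. Then $f-p^ny$ is an invariant lift.

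For injectivity, note that $p^nx\in W^s(F)^{G,r}$ implies $x\in W^s(F)^{G,r}$. This proves (7.1), and part 1 follows on passing to the limit. ∎

### Part 2

We first recall why $W^s(\mathbf C)\otimes T$ has an $H_\infty$-invariant basis for large $s$ (compare [K2]). We use the inequality
$$v_s(x)\ge v_{s_0}(x)+s-s_0\qquad(x\in pW^{s_0}(\mathbf C),\ s\ge s_0).\tag{7.2}$$

By Hilbert 90, $\mathbf C\otimes T/p$ has an $H_\infty$-invariant basis. Lift its matrix, and the inverse matrix, by Teichmüller representatives. The product of the lifts is $1$ modulo $p$. By (7.2), we therefore obtain a basis of $W^{s_0}(\mathbf C)\otimes T$ for some $s_0$.

In this basis, the cocycle $U_h$ of $H_\infty$ is bounded and congruent to $1$ modulo $p$. By (7.2), $v_s(U_h-1)\ge2$ for large $s$. For $s>1$, the ring $W^s(\mathbf C)$ satisfies (T1) with $c=1$: use $[\theta]/\operatorname{Tr}[\theta]$, with $\theta$ from (F1). Step 1 of Lemma 4.1 uses only (T1) and applies equally to $\mathrm M_m(W^s(\mathbf C))$. It produces the invariant basis.

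Thus $(W^s(\mathbf C)\otimes T)^{H_\infty}$ is free of rank $m$ over $W^s(F)$, with a continuous semilinear $\Gamma$-action. By Theorem B it has a locally analytic basis. This remains a locally analytic basis when $s$ increases. By the last step of §6, it is a basis of the locally analytic vectors for every larger $s$. Taking the union over $s$ proves part 2. ∎

### Part 3

Let $\mathbf E=k((\pi))\subset F$ be the field of norms, on which $\Gamma$ acts continuously and faithfully [W]. We use the theorem of Berger–Rozensztajn [BR, Theorem A]. For $\dim\Gamma=1$ it says that
$$F^{\rm la}=\bigcup_{j\geq0}\varphi^{-j}(\mathbf E).\tag{7.3}$$

Choose an open normal subgroup $G=\gamma^{\mathbf Z_p}\cong\mathbf Z_p$ of $\Gamma$, contained in inertia, with $v(\gamma\pi/\pi-1)>0$. We first find $r$ such that $F^{G,r}=\mathbf E$.

Put $\nabla=\gamma-1$. The orbit map of $x$ has Mahler coefficients $\nabla^ix$. Let $\sigma_n=v(\gamma^{p^n}\pi/\pi-1)$. On $\mathbf E$, the operator $\nabla^{p^n}=\gamma^{p^n}-1$ raises valuations by at least $\sigma_n$. Hence $\sigma_{n+1}\ge p\sigma_n$, and $\sigma=\lim\sigma_n/p^n$ exists in $(0,\infty]$. The same estimate gives a continuous inclusion
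$$\varphi^{-j}(\mathbf E)\subset F^{G,r}\qquad\text{whenever } r<\sigma/p^j.$$

Suppose $\sigma=\infty$. By (7.3), the complete group $F^{G,r}$ is then the union of its closed subgroups $\varphi^{-j}(\mathbf E)$. By Baire's theorem, one of them is open. It is then open in $\varphi^{-j-1}(\mathbf E)$, which is false. So $\sigma<\infty$.

For $x\in\mathbf E\setminus\mathbf E^p$, Taylor's formula gives
$$v(\nabla^{p^n}x)=\sigma_n+v(\pi\,dx/d\pi)\qquad(n\gg0).$$
Therefore $x^{1/p^j}\notin F^{G,r}$ when $r>\sigma/p^j$. Fix $r$ with $\sigma/p<r<\sigma$. Then (7.3) gives $F^{G,r}=\mathbf E$.

For large $s$, put $A_s=W^s(F)^{G,r}$. By §3 this is a subring, and it is $\Gamma$-stable because $G$ is normal. By (7.1), $A_s/p=\mathbf E$ and $A_s\cap p^nW(F)=p^nA_s$. So the $p$-adic closure of $A_s$ in $W(F)$ is a Cohen ring for $\mathbf E$.

These closures increase with $s$ and have the same residue field, so they all equal one ring $A$. Finally, $v_{ps}(\varphi x)=p\,v_s(x)$ gives $\varphi(A_s)\subset A_{ps}$. Hence $A$ is $\varphi$-stable, and it contains the dense subring $A_s\subset W^\dagger(F)$. ∎
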